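\documentclass[twoside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Blow-up for linearly degenerate systems]{Gradient blow-up at small amplitude for linearly degenerate conservation laws in one space dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider one-dimensional hyperbolic systems of conservation laws whose characteristic fields are all linearly degenerate. According to a conjecture of Majda, a smooth solution of such a system can be continued as long as its values stay in a compact part of the state space. We disprove the one-dimensional conjecture. We construct a system, with a uniformly convex entropy and speeds of constant multiplicity, that has smooth solutions of arbitrarily small amplitude whose gradient blows up in finite time. A second counterexample is strictly hyperbolic.

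The solutions consist of weakly nonlinear waves that regenerate one another on smaller and smaller scales. Their resonant interactions are governed by Hamiltonian amplitude equations.
\end{abstract}

\maketitle

\section{Introduction}

Plane waves in continuum physics are described by hyperbolic systems
\begin{equation}\label{cl}
u_t+f(u)_x=0,\qquad x\in\R,\quad u\in\mathcal O\subset\R^n .
\end{equation}
When a characteristic field is genuinely nonlinear, waves steepen and $u_x$ can become infinite while $u$ remains small \cite{john,lax}. The system is called \emph{totally linearly degenerate} if every eigenvalue $s(u)$ of $Df(u)$ satisfies $\nabla s\cdot r=0$ for all its eigenvectors $r$. Then no simple wave steepens. Examples are the Chaplygin gas and the Born--Infeld equations \cite{brenier}.

Majda \cite[p.~89]{majda} conjectured that for such systems the gradient catastrophe never occurs. In one space dimension the assertion is the following.

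\smallskip
\noindent(M) \emph{If a smooth solution of a totally linearly degenerate system on $[0,T)\times\R$, $T<\infty$, is constant for large $|x|$ and takes its values in a compact subset of $\mathcal O$, then $u_x$ is bounded.}
\smallskip

The hypothesis on the values is needed, see \cite{neves-serre}. Statement (M) is true for two equations \cite{rs} and for rich systems \cite{serre}. Li, Peng, Yang and Zhou \cite{lpyz} extended it to several classes with a block structure and recorded the general case as open; see also \cite{li}. For strictly hyperbolic, totally linearly degenerate systems, Bressan \cite{bressan} proved that smooth data with small total variation have global smooth solutions. The one-dimensional results are a main piece of evidence for the conjecture in several dimensions \cite{fkk}, where global existence is known for special systems and data \cite{dxy,wang-wei}.

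Data of small amplitude and large variation behave differently, because oscillations of three families can resonate \cite{majda-rosales}. Joly, M\'etivier and Rauch \cite{jmr} showed that resonance may amplify the variation by an arbitrarily large factor. Jenssen \cite{jenssen} obtained blow-up from an infinite pattern of interactions, in systems that have a genuinely nonlinear field and no convex entropy. Neither result contradicts (M).

Here we show that (M) is false. We construct an analytic, totally linearly degenerate system on a ball, with a uniformly convex entropy and speeds of constant multiplicity. In every neighborhood of the center $u_*$ of the ball it has a solution with $u(0,\cdot)-u_*\in C_c^\infty$ and
\begin{equation}\label{rates}
\|u_x(t)\|_{L^\infty}\asymp\frac1{T-t},\qquad
\|u_x(t)\|_{L^1}\asymp\log\frac1{T-t}\qquad\text{as }t\to T .
\end{equation}
We also obtain \eqref{rates} for a strictly hyperbolic system. In that case $\mathcal O$ is a neighborhood of the range of the solution, not a ball. Both systems are built for the purpose, and we do not claim that the blow-up is stable under perturbation of the data.

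The method is taken from the study of surface waves by Secchi \cite{secchi}, who follows Al\`i and Hunter \cite{ali-hunter,hunter}. There the second order terms of a weakly nonlinear expansion give a quadratic Hamiltonian amplitude equation. In suitably weighted variables, the cyclic symmetry of its kernel yields a conserved quadratic quantity. We apply this to waves with the phases $\log|x-\la t|$, which resonate only near certain rays $x/t=\xi_0$. The weights now depend on $\xi_0$. A wave created on one ray can therefore count for more on another, and a closed chain of interactions can sustain itself until the rays meet.

Our amplitude equations are the three-wave equations with linear detuning, known from plasma physics \cite{rosenbluth}. The adiabatic conversion in Lemma \ref{conv} is familiar in optics \cite{porat-arie}. The idea of designing the couplings so as to produce a self-repeating cascade appears in Tao \cite{tao}.

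We proceed in the following order. Sec.~\ref{system} defines the system. In Sec.~\ref{expansion} we introduce self-similar solutions and their expansion. Sec.~\ref{second} treats the amplitude equations and closes the chain. In Sec.~\ref{sonic} we continue solutions through the sonic points. In Sec.~\ref{blowup} we obtain exact solutions and the main result, Theorem \ref{main}. The strictly hyperbolic example is Theorem \ref{strict} in Sec.~\ref{strictsec}. An averaging lemma is proved in the Appendix.

\section{The hyperbolic system}\label{system}

We write
\[
D_s=\p_t+s\p_x,\qquad \{\phi,\psi\}=\phi_t\psi_x-\phi_x\psi_t .
\]
Let $L(\phi_t,\phi_x)$ be a Lagrangian for a real vector $\phi$, considered near a state where $L_{\phi_t\phi_t}>0>L_{\phi_x\phi_x}$. With $\pi=L_{\phi_t}$ and $H(\phi_x,\pi)=\pi\cdot\phi_t-L$, the Euler--Lagrange equations are the conservation laws
\begin{equation}\label{ham}
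(\phi_x)_t=(H_\pi)_x,\qquad \pi_t=(H_{\phi_x})_x .
\end{equation}
The energy $H$ is an entropy. Its Hessian is the positive definite form $L_{\phi_t\phi_t}(d\phi_t,d\phi_t)-L_{\phi_x\phi_x}(d\phi_x,d\phi_x)$. Define the symmetric matrix $M(s)$ by
\[
\zeta\cdot M(s)\zeta=D^2L(r,r),\qquad r=(-s\zeta,\zeta).
\]
The speeds of \eqref{ham} are the roots of $\det M(s)$. In the variables $(\phi_t,\phi_x)$, the eigenvectors are the vectors $r$ with $M(s)\zeta=0$.

\begin{lemma}\label{ld}
If $L$ is a polynomial of degree at most two in the first derivatives and the brackets of the components of $\phi$, then every speed of locally constant multiplicity is linearly degenerate.
\end{lemma}

\begin{proof}
Brackets are affine on lines of direction $r$, so $D^3L(r,r,r)=0$. Let $\zeta\ne0$ be a smooth field of null vectors. Differentiating $\zeta\cdot M(s)\zeta=0$ along $r$ gives $(\zeta\cdot\p_sM\zeta)\,\nabla s\cdot r=0$. The quadratic polynomial $s\mapsto\zeta\cdot M(s)\zeta$ has a positive leading coefficient and is negative at $0$. Its roots are therefore simple, and $\nabla s\cdot r=0$.
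\end{proof}

We take six complex unknowns $\phi_j$, $j=\pm1,\pm2,\pm3$, and identify $\C$ with $\R^2$. ``Analytic'' will mean real analytic. Each field has two speeds $\la_j,\mu_j$ and a charge $n_j$:
\[
(\la_j,\mu_j,n_j)=(5,-11,1),\quad(c,-20,2),\quad(1,-7,1)\qquad\text{for }j=1,2,3,
\]
and $(\la_{-j},\mu_{-j},n_{-j})=(-\la_j,-\mu_j,n_j)$. The number $c$ is close to $100$ and will be fixed in Lemma \ref{balance}. For $g\in\C^3$ let
\begin{equation}\label{lagr}
L=\frac12\sum_j\re\big(\ov{D_{\la_j}\phi_j}\,D_{\mu_j}\phi_j\big)+L^++L^-,
\end{equation}
where
\begin{multline*}
L^+=\re\Big[\ov{D_{\mu_2}\phi_2}\,\big(g_1\{\phi_3,\phi_{-1}\}+g_2\{\phi_1,\phi_{-1}\}+g_3\{\phi_3,\phi_{-3}\}\big)\Big]\\
+\re\sum_{j=1}^3d_j\{\phi_{-j},\phi_1\}\ov{\{\phi_{-j},\phi_3\}},
\end{multline*}
\[
d_1=-\frac{15}{c+5}\,g_2\bar g_1,\qquad
d_2=\frac{(c+20)^2}{(c-1)(c+7)}\,g_1\bar g_3,\qquad
d_3=-\frac{21}{c-1}\,g_1\bar g_3 .
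\]
The term $L^-$ is obtained from $L^+$ by replacing each $\phi_j$ by $\phi_{-j}$, and $\mu_2$ by $\mu_{-2}$. Since $\la_j\mu_j<0$, the preceding discussion applies near the zero state, uniformly for bounded $g$.

We label the unknowns, or \emph{modes}, by the set of speeds
\[
\Lambda=\{\pm1,\pm5,\pm7,\pm11,\pm20,\pm c\}.
\]
With $e_j=|\la_j-\mu_j|^{-1/2}$, put
\[
\p_x\phi_j=e_j(u_{\la_j}+u_{\mu_j}),\qquad \pi_j=\tfrac12(\mu_j-\la_j)e_j(u_{\la_j}-u_{\mu_j}).
\]
Then
\begin{equation}\label{Ds}
D_s\phi_j=e_j\big[(s-\la_j)u_{\la_j}+(s-\mu_j)u_{\mu_j}\big]+O(|u|^2),
\end{equation}
and \eqref{ham} becomes \eqref{cl} for $u\in\C^\Lambda$, with $f_\la=2\sgn(\la)\,\p H/\p\bar u_\la$. The cubic part of $H$ is minus that of $L$, evaluated on the linear part of \eqref{Ds}. Hence
\begin{equation}\label{H}
H=\frac12\sum_\la|\la||u_\la|^2+\sum_{(\alpha,\beta;\gamma)}\Gamma_{\alpha\beta\gamma}\re\big(g_ju_\alpha u_\beta\bar u_\gamma\big)+O(|u|^4),
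\end{equation}
with real $\Gamma_{\alpha\beta\gamma}\neq0$. The second sum runs over 24 \emph{triads}. Twelve have $\gamma=c$ and $(\alpha,\beta)$ in
\[
\{1,-7\}\times\{-5,11\},\qquad\{5,-11\}\times\{-5,11\},\qquad\{1,-7\}\times\{-1,7\},
\]
with $j=1,2,3$ respectively. The other twelve are their negatives.

Let $n_\la$ be the charge of the field to which $\la$ belongs, let $N=\operatorname{diag}(n_\la)$, and let $(\mathcal Ru)_\la=u_{-\la}$. The Lagrangian is invariant under $\phi_j\mapsto e^{in_j\theta}\phi_j$ and under $\phi_j(t,x)\mapsto-\phi_{-j}(t,-x)$. Thus
\begin{equation}\label{sym}
f(e^{i\theta N}u)=e^{i\theta N}f(u),\qquad f(\mathcal Ru)=-\mathcal Rf(u).
\end{equation}

The quartic terms of $L$ serve only to give the last assertion of the next lemma.

\begin{lemma}\label{speeds}
Near $u=0$ the system has twelve analytic speeds
\[
s_\la(u)=\la+\ell_\la(u)+O(|u|^3),\qquad\la\in\Lambda,
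\]
with $\ell_\la$ quadratic. Each has multiplicity two and is linearly degenerate. Let $\la<0$, and suppose that only $u_1,u_5,u_c$, and also $u_{-5}$ if $\la=-1$, may be nonzero. Then $\ell_\la(u)$ is a linear combination of $|u_1|^2$ and $|u_5|^2$.
\end{lemma}

\begin{proof}
The derivative of $\{\phi_i,\phi_j\}$ along $r$ is $\zeta_jD_s\phi_i-\zeta_iD_s\phi_j$. It follows that $M(s)$ is a Hermitian $6\times6$ matrix. Its complex determinant is a real polynomial with twelve simple roots near $\Lambda$, and each kernel is a complex line. Lemma \ref{ld} gives the linear degeneracy.

For $j>0$ we have
\[
M_{-j,-j}=(s+\la_j)(s+\mu_j)+2\re\big(d_jD_s\phi_1\ov{D_s\phi_3}\big).
\]
Up to quadratic terms,
\begin{align*}
M_{2,-1}&=-(s+20)(g_2D_s\phi_1+g_1D_s\phi_3),& M_{2,-3}&=-(s+20)g_3D_s\phi_3,\\
M_{-2,-3}&=(s-20)(g_1D_s\phi_1+g_3D_s\phi_3),& M_{-2,-1}&=(s-20)g_2D_s\phi_1 .
\end{align*}
The corresponding expressions with opposite indices involve only $\phi_{-1},\phi_{-3}$. Apart from conjugates, no other entry has a linear part. A speed of the field $l$ solves
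\[
M_{ll}=\sum_{i\ne l}|M_{il}|^2/M_{ii}+O(|u|^3).
\]
If $l>0$, its quadratic part involves only $\phi_{-1},\phi_{-3}$, and vanishes on the stated subspace. If $l=-j$ and $s=-\la_j$, the number $d_j$ is exactly the coefficient of $D_s\phi_1\ov{D_s\phi_3}$ on the right. What remains is a combination of $|D_s\phi_1|^2$ and $|D_s\phi_3|^2$, plus terms in $\phi_{-1},\phi_{-3}$ when $l=-2$. Now use \eqref{Ds}.
\end{proof}

\section{The asymptotic expansion}\label{expansion}

We put the singularity at the origin and look for solutions
\begin{equation}\label{ansatz}
u(t,x)=e^{i\omega N\log|t|}\,U(\xi),\qquad \xi=x/t,\quad t<0 .
\end{equation}
By \eqref{sym} the equation for $U$ is
\begin{equation}\label{ode}
(\xi-Df(U))U'=i\omega NU .
\end{equation}
For $\xi\le-2c$ we use $\sigma=1/\xi$ and $V(\sigma)=e^{-i\omega N\log|\xi|}U(\xi)$. Then $u=e^{i\omega N\log|x|}V(t/x)$ and
\begin{equation}\label{odeV}
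(1-\sigma Df(V))V'=-\omega Df(V)(iNV),
\end{equation}
which is regular at $\sigma=0$. Values and analyticity at $\xi=-\infty$ always refer to $V$.

A \emph{profile} is an analytic solution on $[-\infty,0]$ such that $U(0)=\mathcal RU(0)$. It extends to $\xi>0$ by $U(\xi)=\mathcal RU(-\xi)$. Formula \eqref{ansatz} then gives a bounded solution of \eqref{cl}, analytic on $\{t\le0\}\setminus\{(0,0)\}$.

We set $\omega=\eps^{-2}$ and $U=\eps a$. Away from the \emph{sonic points} $\xi\in\Lambda$, equation \eqref{ode} reads
\begin{equation}\label{exp}
a'=i\eps^{-2}K(\xi)a+i\eps^{-1}Q(\xi,a)+i\,\mathcal C(\xi,a)+O(\eps).
\end{equation}
Here $K=\operatorname{diag}(k_\la)$ with $k_\la=n_\la/(\xi-\la)$, while $Q$ is quadratic and $\mathcal C$ is cubic in $(a,\bar a)$. By \eqref{H}, a triad contributes to $Q_\gamma$ and $Q_\alpha$ the terms
\begin{equation}\label{Q}
\sgn(\gamma)\frac{k_\alpha+k_\beta}{\xi-\gamma}\,\Gamma_{\alpha\beta\gamma}\,g_ja_\alpha a_\beta,\qquad
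\sgn(\alpha)\frac{k_\gamma-k_\beta}{\xi-\alpha}\,\Gamma_{\alpha\beta\gamma}\,\bar g_j\bar a_\beta a_\gamma .
\end{equation}
Its contribution to $Q_\beta$ is found by exchanging $\alpha$ and $\beta$.

Of the cubic term we need only the following property.

\smallskip
\noindent(P) \emph{The coefficient of $|a_\mu|^2a_\la$ in $\mathcal C_\la$ is a real linear combination of the $|g_j|^2$.}
\smallskip

\noindent It follows from three symmetries. The scaling $(\phi,g)\mapsto(r\phi,g/r)$ shows that the coefficient is a quadratic form in $(g,\bar g)$. Conjugation of $\phi$ and $g$ shows that this form has real coefficients. Finally, $L$ is unchanged if $\phi_{\pm j}$ are rotated by $\theta_j$ and $g_1,g_2,g_3$ by $\theta_2-\theta_1-\theta_3$, $\theta_2-2\theta_1$, $\theta_2-2\theta_3$. The only invariant quadratic monomials in $(g,\bar g)$ are the $|g_j|^2$.

The first order equations $a'=i\eps^{-2}Ka$ give the waves $u_\la=\text{const}\cdot|x-\la t|^{i\omega n_\la}$. Such a wave is singular on its sonic line unless it vanishes. Each mode must therefore be absent at its own sonic point, and be created elsewhere by the quadratic terms.

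\section{The second order equations}\label{second}

\subsection{The resonances}

The terms \eqref{Q} can be absorbed in a corrector of order $\eps$, except near a zero of
\[
\Delta=k_\alpha+k_\beta-k_\gamma=\frac{(\alpha+\beta-2\gamma)\xi+\gamma(\alpha+\beta)-2\alpha\beta}{(\xi-\alpha)(\xi-\beta)(\xi-\gamma)} .
\]
Each triad has exactly one such \emph{resonance}, and it is a simple zero. Twelve resonances are negative. Three of them, said to be of type I, will create the modes $-5,-c,-1$:
\[
\xi_1=-2+\frac9{c+2},\qquad \xi_2=-\frac{25}c,\qquad \xi_3=-\frac1c .
\]
Their triads are $(1,-5;c)$, $(-5,5;-c)$, $(-1,1;-c)$, with couplings $g_1,g_2,g_3$. The other nine are listed below, with their positions for $c=100$ rounded to two decimals.
\[
\begin{array}{cc|cc|cc}
\multicolumn{2}{c|}{\text{type II}}&\multicolumn{4}{c}{\text{type III}}\\ \hline
(-11,-5;c)&-7.92&(-5,-11;-c)&-8.10&(7,-11;-c)&-2.83\\
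(-7,-5;c)&-5.99&(-1,-11;-c)&-6.27&(11,-11;-c)&-1.21\\
(-7,-1;c)&-3.91&(-1,-7;-c)&-4.09&(7,-7;-c)&-0.49
\end{array}
\]
For $c$ near $100$ these twelve points and the sonic points are distinct and keep their order.

Equation \eqref{odeV} also has the form \eqref{exp}, with the same quadratic monomials and with $k_\la$ replaced by $-n_\la\la/(1-\sigma\la)$. It has no resonance for $-1/(2c)\le\sigma\le0$; at $\sigma=0$ this holds because $\alpha+\beta\ne2\gamma$.

\subsection{The amplitude equations}

Near a resonance $\xi_0$ we put $z=(\xi-\xi_0)/\eps$ and introduce weighted amplitudes by
\begin{equation}\label{weights}
a_\la=\frac{\sqrt{n_\la}}{|\xi_0-\la|}\,A_\la\exp\Big(i\eps^{-2}\int_{\xi_0}^\xi k_\la\Big).
\end{equation}
As $\eps\to0$, the resonant terms \eqref{Q} give
\begin{equation}\label{amp}
\begin{cases}
\p_zA_\alpha=i\sgn(\alpha)\,\bar Ge^{-i\theta z^2/2}\bar A_\beta A_\gamma,\\
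\p_zA_\beta=i\sgn(\beta)\,\bar Ge^{-i\theta z^2/2}\bar A_\alpha A_\gamma,\\
\p_zA_\gamma=i\sgn(\gamma)\,Ge^{i\theta z^2/2}A_\alpha A_\beta ,
\end{cases}
\end{equation}
and the other amplitudes are constant. Here
\[
\theta=\Delta'(\xi_0)\ne0,\qquad G=g_j\Gamma_{\alpha\beta\gamma}\prod_{\la=\alpha,\beta,\gamma}\frac{\sqrt{n_\la}}{|\xi_0-\la|}.
\]
Since the same $G$ appears in all three equations, the quantities
\begin{equation}\label{MR}
\sgn(\alpha)|A_\alpha|^2+\sgn(\gamma)|A_\gamma|^2,\qquad \sgn(\beta)|A_\beta|^2+\sgn(\gamma)|A_\gamma|^2
\end{equation}
are conserved. These are the Manley--Rowe relations.

To compare \eqref{amp} with \eqref{exp} we use two conventions. A \emph{twist} is a map
\[
T(a)_\la=a_\la\exp i\Big(\theta_\la+\sum_{\mu,j}\tau_{\la\mu j}|g_j|^2|a_\mu|^2\Big),
\]
where the real numbers $\theta_\la,\tau_{\la\mu j}$ depend only on $\eps$ and $\tau_{\la\mu j}=O(|\log\eps|)$. We write $F\simeq\tilde F$ if $F-\tilde F=O(\eps^\kappa)$ for some $\kappa>0$, in the $C^1$ norm with respect to the data and $g$. The maps $\tilde F$ below have $C^2$ norms bounded by powers of $|\log\eps|$, so this relation is preserved by composition.

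\begin{lemma}\label{passage}
\emph{(i)} Let $J$ be $[-\infty,-2c]$, or a compact interval without sonic points and resonances. On bounded sets of $(a,g)$, the flow of \eqref{exp} across $J$ is $\simeq$ a twist, and the moduli $|a_\la|$ vary by $o(1)$ on $J$.

\emph{(ii)} There are real linear forms $\Omega_\la$ in the $|GA_\mu|^2$ such that, for each $A^-$, exactly one solution of \eqref{amp} satisfies
\[
A_\la(z)=(A^-_\la+o(1))\,e^{i\Omega_\la(A^-)\log|z|}\qquad\text{as }z\to-\infty .
\]
The set $\mathcal D$ of $(A^-,g)$ for which this solution is global and bounded is open. On $\mathcal D$ the same formula holds as $z\to+\infty$ with a vector $A^+=S(A^-)$, smooth in $(A^-,g)$. Where $A^-_\alpha=A^-_\beta=A^-_\gamma=0$, the derivative of $S$ in $A^-$ is the identity.

\emph{(iii)} Let the compact interval $J$ contain no sonic point and exactly one resonance, in its interior. Near any compact subset of $\mathcal D$ that is invariant under rotations of the individual modes, the flow across $J$ is $\simeq T_+\circ S\circ T_-$. Here $T_\pm$ are twists, and $S$ is transferred to the variables $a$ by the constant weights in \eqref{weights}. On $J$, the weighted moduli differ by $o(1)$ from those of the corresponding solution of \eqref{amp}.
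\end{lemma}

The proof is given in the Appendix.

Consider now the resonance $\xi_j$ of type I, and assume that the mode $-\la_j$ is absent at $z=-\infty$. Let $\rho=|A_{-\la_j}|^2$. By \eqref{MR} the other two squared moduli are
\begin{equation}\label{mp}
\begin{array}{lll}
|A_1|^2=m-\rho,&|A_c|^2=p+\rho&\text{if }j=1,\\
|A_{-5}|^2=m-\rho,&|A_5|^2=p+\rho&\text{if }j=2,\\
|A_1|^2=m-\rho,&|A_{-c}|^2=p-\rho\quad&\text{if }j=3,
\end{array}
\end{equation}
with constants $m,p$. We assume that $m,p>0$, and that $p>m$ if $j=3$. These solutions are bounded.

System \eqref{amp} is invariant under rotations of the three modes accompanied by a rotation of $G$. This has two consequences. First, the transfer
\[
\rho(+\infty)=B_j(|G|/|\theta|^{1/2},m,p)
\]
is a smooth function, independent of all phases and of $c$. Second, a rotation of $g_j$ rotates the outgoing mode $-\la_j$ by the same or the opposite angle, and leaves the other outgoing modes unchanged.

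\begin{lemma}\label{conv}
For almost every such $(m,p,b)$ with $0<b<m$, the equation $B_j(G,m,p)=b$ has a root $G>0$ at which $\p_GB_j\ne0$.
\end{lemma}

\begin{proof}
We have $B_j(0,m,p)=0$. By the theorems of Sard and Fubini, it suffices to show that $B_j\to m$ as $G\to\infty$.

Normalize $|\theta|=1$ and $G>0$. Let $Y=e^{i\theta z^2/2}A_\alpha A_\beta\bar A_\gamma$, so that
\[
|Y|^2=R(\rho):=\rho(m-\rho)(p\pm\rho).
\]
After changing the signs of $\re Y$ and $\im Y$ if necessary, \eqref{amp} gives $\p_z\rho=2G\im Y$ and $\p_zY=izY+iGR'(\rho)$. With $\psi=\arg Y$, this is the flow of the Hamiltonian $z\rho+2G\sqrt R\cos\psi$ for the area form $d\rho\,d\psi$. It is smooth on the sphere with height $\rho\in[0,m]$ and longitude $\psi$. In the time $\vartheta=\arctan(z/G)$ the Hamiltonian is $h_\vartheta/\nu$, where
\[
h_\vartheta=\rho\sin\vartheta+2\sqrt R\cos\psi\cos\vartheta,\qquad\nu=G^{-2}\cos^3\vartheta .
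\]

The function $2RR''-R'^2$ is negative at $0$ and at $m$, and its derivative $2RR'''$ has constant sign in between. So $(\sqrt R)''<0$ on $(0,m)$. Hence $h_\vartheta$ has a unique maximum point, which is nondegenerate, for every $|\vartheta|\le\pi/2$. This point moves smoothly from the pole $\rho=0$ to the pole $\rho=m$.

Bring it to rest by a smooth family of rotations of the sphere. The Hamiltonian becomes $\tilde h_\vartheta/\nu$, where $\tilde h_\vartheta$ is the rotated $h_\vartheta$ plus $\nu$ times a smooth function independent of $G$. For large $G$ its maximum point $P_\vartheta$ is uniformly nondegenerate and has velocity $O(G^{-2})$. Therefore the gradient of $\p_\vartheta\tilde h_\vartheta$ at $P_\vartheta$ is $O(G^{-2})$.

Along our solution $P(\vartheta)$, the quantity $E=\tilde h_\vartheta(P_\vartheta)-\tilde h_\vartheta(P(\vartheta))$ is comparable to $|P(\vartheta)-P_\vartheta|^2$, and
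\[
|E'|=|(\p_\vartheta\tilde h_\vartheta)(P_\vartheta)-(\p_\vartheta\tilde h_\vartheta)(P(\vartheta))|\le C(E+G^{-4}).
\]
Since $E\to0$ as $\vartheta\to-\pi/2$, we get $E=O(G^{-4})$. Letting $\vartheta\to\pi/2$ proves the claim.
\end{proof}

\subsection{The balance of amplitudes}

We follow the intensities $|a_\la|^2/n_\la$ from $\xi=-\infty$ to $\xi=0$, at the level of the amplitude equations. At $-\infty$ let only the modes $5,c,1$ be present, with intensities $I_5,I_c,I_1>0$. At each resonance of type II only the mode $c$ of the triad is present, and at each resonance of type III none is. Nothing changes at these points.

At $\xi_j$ the intensity of each mode $\la$ of the triad changes by $\pm b_j/(\xi_j-\la)^2$. Here $b_j$ is the transfer, and the signs are those of \eqref{mp}. The modes $\la$ and $-\la$ thus reach $\xi=0$ with equal intensities if and only if
\begin{equation}\label{bal}
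\begin{aligned}
I_5&=\frac{b_1}{(5+\xi_1)^2}-\frac{b_2}{(5+\xi_2)^2}-\frac{b_2}{(5-\xi_2)^2},\\
I_c&=-\frac{b_1}{(c-\xi_1)^2}+\frac{b_2}{(c+\xi_2)^2}-\frac{b_3}{(c+\xi_3)^2},\\
I_1&=\frac{b_1}{(1-\xi_1)^2}+\frac{b_3}{(1+\xi_3)^2}+\frac{b_3}{(1-\xi_3)^2}.
\end{aligned}
\end{equation}
For given $I_5,I_c,I_1$, the transfer $b_j$ is a function of $|g_1|,\dots,|g_j|$.

\begin{lemma}\label{balance}
There exist $c$ arbitrarily close to $100$ and $I_5,I_c,I_1>0$ such that \eqref{bal}, as a system for $(|g_1|,|g_2|,|g_3|)$, has a positive solution $(g_1^0,g_2^0,g_3^0)$ with nonzero Jacobian.
\end{lemma}

\begin{proof}
First regard $b=(b_1,b_2,b_3)$ and $c$ as free, and define $I_5,I_c,I_1$ by \eqref{bal}. The constants in \eqref{mp} are then
\begin{align*}
m_1&=(1-\xi_1)^2I_1,& p_1&=(c-\xi_1)^2I_c,\\
m_2&=\Big(\frac{5+\xi_2}{5+\xi_1}\Big)^2b_1,& p_2&=\Big(\frac{c+5}{c-5}\Big)^2(m_2-b_2)-b_2,\\
m_3&=b_3+\Big(\frac{c+1}{c-1}\Big)^2b_3,& p_3&=\Big(\frac{c+\xi_3}{c+\xi_2}\Big)^2b_2 .
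\end{align*}
For $c=100$ the matrix of \eqref{bal}, with its second row multiplied by $10^4$, is to the digits shown
\[
\begin{pmatrix}0.10485&-0.08060&0\\-0.9628&1.0050&-1.0002\\0.11795&0&2.0006\end{pmatrix}.
\]
Its determinant exceeds $0.06$. For $b=(10,11,1)$ we find
\[
(m_j,p_j)\approx(26.96,\,0.44),\quad(23.66,\,4.46),\quad(2.04,\,11.05).
\]
So near this point $(b,c)$ the intensities are positive, $0<b_j<m_j$, $p_j>0$, and $p_3>m_3$.

Each map $(b,c)\mapsto(m_j,p_j,b_j)$ is a submersion there. For $j=1$ it suffices to vary $b$. For $j=2,3$ the displayed formulas recover $(c,b_1,b_2)$, respectively $(c,b_2,b_3)$, smoothly from the image. For almost every nearby $(b,c)$, Lemma \ref{conv} therefore applies to all three triples, and it provides $g_1^0,g_2^0,g_3^0$. With the intensities now held fixed, the matrix $\p b_j/\p|g_i|$ is triangular with nonzero diagonal. Since the matrix of \eqref{bal} is invertible, the Jacobian is nonzero.
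\end{proof}

We fix these constants from now on. At any point $\xi\le0$ that is not a resonance, the \emph{reference set} consists of all $(a,g)$ such that $|g_j|=g_j^0$ and $a$ has the intensities just described.

\section{The sonic points}\label{sonic}

\begin{lemma}\label{son}
Let $\la\in\Lambda$ be negative. Fix $\delta>0$ small, and let $\eps$ be small. For $(a,g)$ in a neighborhood of the reference set, independent of $\eps$, there is an analytic solution $U=\eps a^r$ of \eqref{ode} on $[\la-\delta,\la+\delta]$ such that $a^r_\mu(\la-\delta)=a_\mu$ for $\mu\ne\la$. It depends analytically on these data and on $g$, and
\[
a_\la^r(\la-\delta)\simeq0,\qquad a^r(\la+\delta)\simeq T(\Pi a),
\]
where $T$ is a twist and $\Pi$ sets the mode $\la$ to zero. Its moduli vary by $o(1)$. The function $\xi-s_\la(U(\xi))$ has exactly one zero, and it is simple.
\end{lemma}

\begin{proof}
\emph{Step 1: coordinates.} For $\mu\ne\la$ let
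\[
W_\mu(u)=\frac{f_\mu(u)-s_\la(u)u_\mu}{\mu-\la}=u_\mu+O(|u|^2).
\]
By linear degeneracy, $\ker DW$ is the eigenspace of $s_\la$, and $s_\la$ is a function of $W$. Put $\eta=\xi-s_\la(U)$. The matrix $(\xi-Df)^{-1}$ equals $\eta^{-1}$ times the eigenprojection, plus an analytic matrix. In the coordinates $v=a_\la$, $w=W(\eps a)/\eps$, equation \eqref{ode} therefore becomes
\begin{equation}\label{fuchs}
\eps^2\eta v'=in_\la v+\eps F_1,\qquad \eps^2w'=iKw+\eps F_2,\qquad \eta'=1-\Theta .
\end{equation}
Here $K$ is restricted to the modes $\mu\neq\la$. The functions $F_1,F_2,\Theta$ are analytic in $(\eta,v,w,g,\eps)$, and their Taylor coefficients in $\eps$ are polynomials in $v,w$ and their conjugates.

At $\eps=0$ we have $F_1=i(\xi-\la)Q_\la$, which does not involve $v$. We also have $\Theta=D\ell_\la(w)\,iKw$ there. This vanishes on the reference set by Lemma \ref{speeds}. We work in a fixed neighborhood of that set where $|\Theta|\le1/2$.

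\emph{Step 2: an almost invariant manifold.} For a function $h(\eta,w,g,\eps)$ define
\[
\mathcal E(h)=\big[in_\la v+\eps F_1-\eta\,D_wh\,(iKw+\eps F_2)-\eps^2\eta(1-\Theta)\p_\eta h\big]_{v=h}.
\]
We claim that for each integer $q$ there is an analytic $h=O(\eps)$ such that $\mathcal E(h)=\eps^4\eta^qE$ with $E$ analytic.

First take $h=\eps h_1+\eps^2h_2+\eps^3h_3$, polynomial in $(w,\bar w)$, and cancel the powers $\eps,\eps^2,\eps^3$ in turn. This requires division by finitely many functions $n_\la-\eta\sum_{\mu\ne\la}l_\mu k_\mu(\la+\eta)$ with $l_\mu\in\mathbb Z$. They do not vanish if $\delta$ is small. Next add terms $\eps^4\eta^jh^{(j)}(w,g,\eps)$, $0\le j<q$, to cancel the powers of $\eta$ in turn. The equation for $h^{(j)}$ has derivative $in_\la+O(\eps)$, so the implicit function theorem solves it. This proves the claim.

Since $\p_vF_1$ and $D_wh$ are $O(\eps)$, the difference $Z=v-h$ satisfies
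\begin{equation}\label{Z}
\eta Z'=i\eps^{-2}n_\la Z+\mathcal BZ+\eps^2\eta^qE,
\end{equation}
where $\mathcal B$ is a real $2\times2$ matrix, analytic in all variables. At $\eps=0$ it depends on $h$ only through $h_1$. Thus $\|\mathcal B\|\le C_1$ for small $\eps$, with $C_1$ independent of $q$. Fix $q>2C_1+3$.

\emph{Step 3: the solution.} Setting $v=h$ in the equation for $w$ gives a nonsingular \emph{reduced equation} of the form \eqref{exp}. Its quadratic monomials are among those of \eqref{Q}, so it has no resonance if $\delta$ is small. It has property (P), because $W$ and $h_1$ respect the three symmetries. The proof of Lemma \ref{passage}(i) applies to it. In particular, a change of variables bounded in $C^2$ together with its inverse makes its vector field bounded in $C^2$, uniformly in $\eps$.

Let $w^\flat$ be the reduced solution with a given value $w^-$ at $\la-\delta$. Along it $\eta'\ge1/2$, so $\eta$ vanishes at exactly one point $\xi_*$.

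We use the Briot--Bouquet theorem \cite[Ch.~4]{iksy}. It states that an analytic system $\eta\,dX/d\eta=F(\eta,X)$ with $F(0,X_0)=0$ has a unique analytic solution with $X(0)=X_0$, provided $D_XF(0,X_0)$ has no positive integer eigenvalue. The series converges locally uniformly in analytic parameters. Apply this to \eqref{fuchs}, with $\eta$ as variable and the second equation multiplied by $\eta$, at the point $w=w^\flat(\xi_*)$, $v=h$. The eigenvalues are $0$ and a nonreal pair. We obtain an analytic solution near $\xi_*$.

\emph{Step 4: estimates.} The matrix $i\eps^{-2}n_\la+\mathcal B$ has no real eigenvalue. Comparing Taylor coefficients in \eqref{Z}, we see that $Z$ vanishes to order $q$ at $\xi_*$. Moreover, on either side of $\xi_*$,
\[
|\eta|\frac{d|Z|}{d|\eta|}\le2C_1|Z|+C\eps^2|\eta|^q .
\]
Integrating the resulting inequality for $|\eta|^{-2C_1}|Z|$ from $\eta=0$ gives $|Z|\le C\eps^2|\eta|^q$. So $w$ solves the reduced equation with an error $O(|Z|/\eps)=O(\eps)$. By Gronwall's lemma and continuation, the solution exists on the whole interval and $w-w^\flat=O(\eps)$.

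Let a dot denote a derivative in $(w^-,g)$ at fixed $\xi$. Then $\dot\eta=O(\eps^2)(|\dot w|+|\dot g|)$, and $Z'=O(|\eta|^{q-1})$ by \eqref{Z}. Differentiating \eqref{Z} gives
\[
|\eta|\frac{d|\dot Z|}{d|\eta|}\le(2C_1+2)|\dot Z|+C\eps^2|\eta|^{q-1}(|\dot w|+|\dot g|).
\]
Since $\dot Z$ vanishes to order $q-1$ at $\xi_*$, we get $|\dot Z|\le C\eps^2\sup(|\dot w|+|\dot g|)$. At $\xi_*$ we have $w=w^\flat$ and $w'=(w^\flat)'$ for all values of the parameters, hence $\dot w=\dot w^\flat$ there. Gronwall's lemma now gives $\dot w-\dot w^\flat=O(\eps)$.

Thus $w^-\mapsto(a^r_\mu(\la-\delta))_{\mu\ne\la}$ is $O(\eps)$-close to the identity in $C^1$. Inverting it on a slightly smaller neighborhood completes the proof.
\end{proof}

\section{Exact profiles and blow-up}\label{blowup}

We define a shooting map $\mathcal F(y,g)$, with $y\in\C^9$ and $g\in\C^3$. At $\xi=-\infty$ prescribe $a_\la=\sqrt{n_\la I_\la}$ for $\la=1,5,c$, and $a_\la=y_\la$ for the other nine modes. Solve the equation to the right. On reaching a point $\la-\delta$, with $\la\in\Lambda$ negative, record
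\[
r_\la=a_\la(\la-\delta)-a_\la^r(\la-\delta)
\]
and continue with the solution $a^r$ of Lemma \ref{son}. On reaching $0$, record
\[
r_\la=a_\la(0)-a_{-\la}(0),\qquad\la>0 .
\]
Set $\mathcal F=(r_\la)_{\la\in\Lambda}\in\C^{12}$. Each zero of $\mathcal F$ gives a profile.

\begin{lemma}\label{exact}
For small $\eps$ the map $\mathcal F$ has a zero at which $D\mathcal F$ is invertible, with $y=o(1)$ and $|g_j|=g_j^0+o(1)$. On $[-\infty,0]$, uniformly in $\eps$, the corresponding function $a$ is bounded, $|a_5|$ and $|a_c|$ are bounded away from zero, and $a_{-11},a_{-20}=o(1)$.
\end{lemma}

\begin{proof}
By Lemmas \ref{passage} and \ref{son}, $\mathcal F\simeq\mathcal G$ on a fixed neighborhood of $\{y=0,\ |g_j|=g_j^0\}$. The model $\mathcal G$ is defined like $\mathcal F$, but with twists, the maps $S$ and the projections $\Pi$, and with $r_\la=a_\la(\la-\delta)$ for $\la<0$.

\emph{The equations $r_5=r_c=r_1=0$.} Let $y=0$. The other nine components of $\mathcal G$ then vanish for all $g$. The moduli at $\xi=0$ depend only on the $|g_j|$, and they match nondegenerately at $|g_j|=g_j^0$ by Lemma \ref{balance}. Twists do not depend on phases. By the rotation property stated before Lemma \ref{conv},
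\[
\arg a_{-\la_j}(0)-\arg a_{\la_j}(0)=\pm\arg g_j+\Psi_j,
\]
where $\Psi_j$ depends only on $\eps$, on $|g_1|,|g_2|,|g_3|$, and on $\arg g_i$ for $i<j$. We can therefore match the phases one after another. This gives a zero $(0,g^\eps)$ of $\mathcal G$. In polar coordinates the derivative of $(r_5,r_c,r_1)$ in $g$ is block triangular there, and its determinant is bounded away from zero uniformly in $\eps$.

\emph{The other nine equations.} We linearize them in $y$ at this zero. A twist rotates each absent mode. A resonance of type III acts as the identity. A resonance of type I does not affect the modes outside its triad. At a resonance of type II, $S$ preserves the set $A_\alpha=A_\beta=0$. By \eqref{MR}, the induced linear map of $(A_\alpha,A_\beta)$ preserves $|A_\alpha|^2-|A_\beta|^2$. So if $A_\alpha$ enters as zero, $|A_\beta|$ does not decrease.

The sonic points and the resonances $(\alpha,\beta)$ of type II are met in the order
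\[
-c,\quad-20,\quad-11,\quad(-11,-5),\quad-7,\quad(-7,-5),\quad-5,\quad(-7,-1),\quad-1 .
\]
Hence $r_\la$ is a rotation of $y_\la$ for $\la=-c,-20,-11,-7$. The modes $-11$ and $-7$ have been reset to zero when they meet the mode $-5$. Thus $r_{-5}$ depends only on $y_{-5}$, and $|r_{-5}|\ge|y_{-5}|$. Next, $r_{-1}$ depends only on $y_{-5}$ and $y_{-1}$, and $|r_{-1}|\ge|y_{-1}|$ when $y_{-5}=0$. Finally, for $\la=7,11,20$, the residual $r_\la$ is a rotation of $y_\la$ plus terms in $y_{-5},y_{-1}$. This derivative is block triangular, with determinant of modulus at least one.

\emph{Conclusion.} We have shown that $|\det D\mathcal G(0,g^\eps)|$ is bounded away from zero. The norm of $D\mathcal G(0,g^\eps)^{-1}$ is therefore bounded by a power of $|\log\eps|$, as is the $C^2$ norm of $\mathcal G$. Since $\mathcal F-\mathcal G=O(\eps^\kappa)$ in $C^1$, the map
\[
X\mapsto X-D\mathcal G(0,g^\eps)^{-1}\mathcal F(X)
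\]
is a contraction of the ball of radius $\eps^{\kappa/2}$ about $(0,g^\eps)$. Its fixed point is a nondegenerate zero of $\mathcal F$. The bounds on $a$ follow from Lemmas \ref{passage} and \ref{son}, because by \eqref{mp} the modes $5$ and $c$ never fall below their initial intensities in the model.
\end{proof}

The couplings found in this way depend on $\eps$. To obtain a single system we count them among the unknowns:
\begin{equation}\label{full}
u_t+f(u;g)_x=0,\qquad g_t=0 .
\end{equation}
We can now state the main result. In its statement, $u$ denotes the full vector of $30$ real unknowns.

\begin{theorem}\label{main}
There is a ball $\mathcal O\subset\R^{30}$, with center $u_*$, on which the system \eqref{full} is analytic, has a uniformly convex entropy, has speeds of constant multiplicity, and is totally linearly degenerate, and for which the following holds.

For every $\delta>0$ and $k\in\mathbb N$ there are $0<T<\infty$ and a solution $u$, smooth on $([0,T]\times\R)\setminus\{(T,0)\}$ and equal to $u_*$ for large $|x|$, such that
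\[
\|u(0,\cdot)-u_*\|_{C^k}<\delta,\qquad\sup|u-u_*|<\delta,
\]
and $u_x$ blows up at time $T$ at the rates \eqref{rates}. In particular \emph{(M)} is false.
\end{theorem}

\begin{proof}
Along a sequence $\eps\to0$ the couplings of Lemma \ref{exact} converge to some $g_*$. Let $u_*=(0,g_*)$. The function $H+|g|^2$ is an entropy of \eqref{full}, with flux $\frac12\sum_\la\sgn(\la)|f_\la|^2$. By \eqref{H} its Hessian at $u_*$ is positive definite. The speeds are the $s_\la$, whose eigenvectors have no $g$-component, and the constant $0$, of multiplicity six. Lemma \ref{speeds} gives the stated properties on a small ball.

Let $u^s$ be the solution \eqref{ansatz}, with its constant $g$. For small $\eps$ in the sequence, its range lies in $\mathcal O$ and $|u^s-u_*|<\delta/2$. The function $|u^s_x|$ is continuous on $\{t\le0\}\setminus\{(0,0)\}$ and homogeneous of degree $-1$. At $t=0$ it equals $\omega|NV(0)|/|x|\ne0$. This gives the rates \eqref{rates} on $|x|\le3$ as $t\to0$.

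To localize, choose a smooth function of $x$, with values in $\mathcal O$ and within $\delta/2$ of $u_*$, that equals $u^s(0,x)$ for $1\le|x|\le4$ and $u_*$ for $|x|\ge5$. The system is symmetric hyperbolic, so it has a smooth solution $\tilde u$ on a short interval $[-T,0]$ with this value at $t=0$ \cite[Ch.~2]{majda}. For small $T$ we have $\sup|\tilde u-u_*|<\delta$, and $\tilde u=u^s$ on $2\le|x|\le3$ by finite speed of propagation. Take $u=u^s$ for $|x|\le3$ and $u=\tilde u$ for $|x|\ge2$. A translation in time and a large dilation of $(t,x)$ give the bound in $C^k$.
\end{proof}

\section{Strict hyperbolicity}\label{strictsec}

The double speeds can be split by coupling two copies of the system.

\begin{theorem}\label{strict}
There is an analytic system \eqref{cl} on a connected open set $\mathcal O\subset\R^{48}$ that is strictly hyperbolic and totally linearly degenerate, with an entropy that is uniformly convex on a ball containing $\mathcal O$, and that has the following solution. It is smooth on $([0,T]\times\R)\setminus\{(T,0)\}$, is constant for large $|x|$, takes its values in a compact subset of $\mathcal O$, and satisfies \eqref{rates}.
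\end{theorem}

\begin{proof}
Fix a small $\eps$, and let $\phi$ be the potential of the solution \eqref{ansatz} given by Lemma \ref{exact}. Introduce six more fields $\psi_l$ and the Lagrangian
\[
L_\tau=L(\phi_t,\phi_x;g)+L(\psi_t,2\psi_x;\tilde g)+\tau\re\sum_{n_j=n_l}\nu_{jl}\{\phi_j,\bar\psi_l\}^2,\qquad \nu_{-j,-l}=\nu_{jl}\in\C .
\]
Here $g,\tilde g$ are constants. Lemma \ref{ld} applies to $L_\tau$, and both symmetries \eqref{sym} persist. For $\tau=0$ and $\tilde g=g$ we have the self-similar solution with $\psi(t,x)=\phi(t,x/2)$. Let $\mathcal K$ be the range of its first derivatives, a compact connected set. Since $\Lambda$ and $2\Lambda$ are disjoint, there are 24 distinct double speeds near $\mathcal K$.

\emph{Step 1: splitting.} Let $s$ be a speed belonging to the field $\phi_j$, with unit null vectors $e^{i\theta}\zeta$. On these vectors the form $\p_sM$ is a nonzero constant. The perturbation adds to $M$ the form
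\[
2\tau\re(e^{2i\theta}\Sigma),\qquad\Sigma=\sum_{n_i=n_l}\nu_{il}\,\zeta_i^2\,\ov{D_s\psi_l}^{\,2}.
\]
Taking the Schur complement on this real plane shows that the speed splits into $s\pm C\tau|\Sigma|+O(\tau^2)$, with $C>0$.

Let $l=n_j\in\{1,2\}$. The coefficient of $\nu_{jl}$ in $\Sigma$ is
\[
\zeta_j^2\,\ov{D_s\psi_l}^{\,2}+\zeta_{-j}^2\,\ov{D_s\psi_{-l}}^{\,2}.
\]
We have $|\zeta_j|=1+O(\eps)$, $\zeta_{-j}=O(\eps)$ and $D_s\psi_{-l}=O(\eps)$. Moreover $|D_s\psi_l|\asymp\eps$ on $[-\infty,0]$, by \eqref{Ds} and Lemma \ref{exact}. So this coefficient never vanishes. The same argument applies to the speeds of the second copy.

For each speed and each $\xi\in[-\infty,0]$, the condition $\Sigma=0$ thus defines a subspace of real codimension two in $\nu$, depending smoothly on $\xi$. The union of these subspaces has measure zero. Fix $\nu$ outside it. By the two symmetries, $\Sigma\ne0$ on all of $\mathcal K$. By compactness, all speeds are simple on a fixed neighborhood of $\mathcal K$, for small $\tau\ne0$ and $(g,\tilde g)$ near its unperturbed value.

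\emph{Step 2: persistence at the sonic points.} Let $\xi_*$ be a point at which $\xi-Df(U(\xi))$ is singular for the unperturbed product profile. For small $\varrho>0$, let $\mathcal A^p$ be the space of series $\sum_jY_j(\xi-\xi_*)^j$ with $Y_j\in\R^{48}$ and $\sum_j(1+j)^p|Y_j|\varrho^j<\infty$. Near this profile, equation \eqref{ode} defines a smooth map from $\mathcal A^1$ to $\mathcal A^0$, depending smoothly on $(g,\tilde g,\tau)$.

By Lemma \ref{son}, the matrix $\xi-Df(U(\xi))$ equals $\operatorname{diag}((\xi-\xi_*)I_2,I_{46})$ up to invertible analytic factors. On scalar series, $\p_\xi$ has index one and $(\xi-\xi_*)\p_\xi$ has index zero. The inclusion $\mathcal A^1\subset\mathcal A^0$ is compact. So the linearized operator is Fredholm of index $46$.

An element of its kernel is determined by the values at $\xi_*$ of the variation of $w$ and of the other copy. Indeed, the linearization of \eqref{fuchs} then determines all Taylor coefficients recursively, because $in_\la+\eps\p_vF_1$ has no real eigenvalue. The kernel thus has dimension at most $46$, and the operator is onto.

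By the implicit function theorem, the nearby analytic solutions form a manifold of dimension $46$, smooth in $(g,\tilde g,\tau)$. They extend over the whole sonic interval, since the equation is nonsingular on the rest of it. For $\tau=0$ this manifold is the product of the family of Lemma \ref{son} with the solutions of the other copy. For small $\tau$ it is therefore still parametrized by the same $46$ real components at the left end of the interval.

\emph{Step 3: conclusion.} Taking the sonic intervals of the two copies disjoint, we can now define the shooting map for $L_\tau$ as in Sec.~\ref{blowup}. It is smooth in $\tau$, and at $\tau=0$ it consists of two copies of $\mathcal F$. By Lemma \ref{exact} and the implicit function theorem it has a zero for small $\tau$. The range of the resulting solution is close to $\mathcal K$. Fix a small $\tau\neq0$, and let $\mathcal O$ be a small connected neighborhood of this range in the conserved variables. By Step 1 the system is strictly hyperbolic on $\mathcal O$. The localization in the proof of Theorem \ref{main} can be done with values in $\mathcal O$, because $\mathcal O$ is open and connected.
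\end{proof}

\appendix
\section{}

\begin{proof}[Proof of Lemma \ref{passage}]
We treat (ii) and (iii). For (i), take any $\xi_0\in J$ and omit the substitution in Step 2. On $[-\infty,-2c]$ use the variable $\sigma$ and no weights. All estimates hold on bounded sets of $(A,g)$, together with the derivatives in these variables.

Define $A$ by \eqref{weights} for all twelve modes. Each monomial in \eqref{exp} acquires a factor $e^{i\Phi/\eps^2}$, where $\Phi(\xi_0)=0$ and $\Phi'$ is an integer combination of the $k_\mu$. We make four substitutions, keeping the letter $A$ for the new unknown.

\emph{Step 1.} For every quadratic term $i\eps^{-1}e^{i\Phi/\eps^2}P(\xi,A)$ with $\Phi'\ne0$ on $J$, we include the correction
\begin{equation}\label{nf}
A\ \longmapsto\ A+\eps\,e^{i\Phi/\eps^2}P(\xi,A)/\Phi' .
\end{equation}
This removes these terms. It changes only the cubic term and the remainder $O(\eps)$. The substitution respects the three symmetries, so (P) still holds. In case (i) the vector field is now bounded uniformly in $\eps$.

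The functions $k_\mu$ are linearly independent. Hence the only cubic monomials in the equation for $A_\la$ with $\Phi'\equiv0$ are the $|A_\mu|^2A_\la$. Let $\mathcal C^{\rm osc}$ be the sum of the other cubic terms.

\emph{Step 2.} Pass to the variable $z$, and note that $\eps\le C\langle z\rangle^{-1}$ on $J$, where $\langle z\rangle=(1+z^2)^{1/2}$. For the three resonant terms the correction in \eqref{nf} is $O(1/|z|)$. We apply it with a cutoff that vanishes for $|z|\le z_0$ and equals one for $|z|\ge2z_0$. For large $z_0$ this substitution is invertible. For $|z|\ge2z_0$, the cubic terms that it generates are of the form $i|g_j|^2|A_\mu|^2A_\la$ with real coefficients $O(1/|z|)$, as one reads off from \eqref{Q}. We obtain
\[
\p_zA=i\Omega^\eps(z,A)A+E^\eps(z,A)+\eps\,\mathcal C^{\rm osc},\qquad
\Omega^\eps=O(\langle z\rangle^{-1}),\quad E^\eps=O(\langle z\rangle^{-2}).
\]
By (P), the matrix $\Omega^\eps$ is real, diagonal, and linear in the $|g_j|^2|A_\mu|^2$.

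The same substitution in \eqref{amp} gives $\p_zA=i\Omega^0A+E^0$, with the same bounds. For large $|z|$ we have $\Omega^0=z^{-1}\operatorname{diag}(\Omega_\la)$, which defines the forms $\Omega_\la$. Taylor expansion of the phases and coefficients at $\xi_0$ gives
\[
|\Omega^\eps-\Omega^0|+|E^\eps-E^0|\le C\eps\langle z\rangle^3 .
\]

\emph{Step 3.} The phases in $\mathcal C^{\rm osc}$ are analytic and nonconstant. By van der Corput's lemma, the integral $\int_{\xi_0}^\xi\mathcal C^{\rm osc}\,d\xi'$, taken at fixed $A$, is $O(\eps^\kappa)$ uniformly on $J$ for some $\kappa>0$. Adding it to $A$ removes $\mathcal C^{\rm osc}$. The new error is $O(\eps^\kappa\langle z\rangle^{-1})$.

\emph{Step 4.} Finally substitute
\[
A\ \longmapsto\ \exp\Big(i\int_0^z\Omega^\eps(z',A)\,dz'\Big)A,
\]
and likewise for $\eps=0$. Since $\Omega^\eps$ depends only on the moduli, this removes the term $i\Omega^\eps A$. The derivatives of the substitution and of its inverse grow at most like powers of $\log\langle z\rangle$. The resulting vector fields $X^\eps$ and $X^0$ satisfy
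\[
X^0=O(\langle z\rangle^{-3/2}),\qquad\int\|X^\eps-X^0\|_{C^2}\,dz=O(\eps^{\kappa'})
\]
for some $\kappa'>0$. The integral is taken over the range of $z$ corresponding to $J$, and is estimated by splitting it at $|z|=\eps^{-1/8}$.

Since $X^0$ is integrable in $z$ with all its derivatives, it has a smooth local flow on the closed line $[-\infty,+\infty]$. Up to fixed twists, its time map from $-\infty$ to $+\infty$ is $S$. The field $X^0$ vanishes to second order where the three modes vanish. This proves (ii).

By Gronwall's lemma the flow of $X^\eps$ differs from that of $X^0$ by a positive power of $\eps$ in $C^1$, uniformly on $J$. The part of the line outside $J$ contributes $O(\eps^{1/2})$ to the latter flow. At the ends of $J$, the substitutions of Steps 1--3 are $\simeq$ the identity. The substitution of Step 4 and the phase factors in \eqref{weights} are twists. This proves (iii).
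\end{proof}

\end{document}
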